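\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}

\begin{document}

\title{A Linear Bound for the Fundamental Group under Positive Bakry-\'Emery Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A complete $n$-dimensional weighted manifold with uniformly positive Bakry-\'Emery Ricci tensor, for instance a shrinking Ricci soliton, is known to have finite $f$-volume and finite fundamental group. We prove that this group and all of its subgroups are generated by at most $Cn$ elements, where $C$ is an absolute constant. The linear order is optimal, and no separate assumption is made on the curvature or the weight. We also give a sharp upper bound for the $f$-volume. The main proof combines an estimate for the entropy of Brownian motion on covering spaces with an entropic Freiman-Ruzsa theorem whose constant is logarithmic in the characteristic.
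\end{abstract}

\section{Introduction}

Throughout, $(M,g,f)$ denotes a connected complete Riemannian $n$-manifold without boundary together with a smooth function $f$. Its Bakry-\'Emery Ricci tensor is $Rc_f=Rc+\nabla^2f$ and its $f$-volume is $Vol_f(M)=\int_Me^{-f}dv_g$. We are mainly concerned with the condition $Rc_f\geq\lambda g$, $\lambda>0$, whose equality case defines the shrinking Ricci solitons.

Naber \cite{N} proved that this condition, together with a bound on $|Rc|$, makes both $Vol_f(M)$ and $\pi_1(M)$ finite; see also X.-M. Li \cite{Li} and Lott \cite{Lo}. The bound on $|Rc|$ is not needed, by work of Morgan \cite{Mo}, Wylie \cite{Wy} and Wei and Wylie \cite{WW}. Our aim is to make both conclusions quantitative. Lens spaces show that the dimension does not control the order of $\pi_1(M)$. Our main result is that it controls the number of generators, and does so linearly.

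\begin{theorem}\label{t:gen}
There is an absolute constant $C$ with the following property. If $(M^n,g,f)$ is complete and $Rc_f\geq\lambda g$ with $\lambda>0$, then $\pi_1(M)$ is a finite group, and each of its subgroups can be generated by at most $Cn$ elements.
\end{theorem}

\begin{remark}
This is optimal up to the value of $C$, even for solitons. The product of $\lfloor n/2\rfloor$ copies of $\R P^2$, with a Gaussian line added if $n$ is odd, requires $\lfloor n/2\rfloor$ generators.

The closest earlier results known to us are the following. Gromov \cite{Gr} bounded the number of generators by an exponential function of $n$ when the sectional curvature is nonnegative. Kapovitch and Wilking \cite{KW} obtained a bound $C(n)$ when $Rc\geq0$, by a compactness argument which gives no estimate of $C(n)$. Jaramillo \cite{J} extended their theorem to weighted manifolds, with a constant depending on a bound for $f$. So Theorem \ref{t:gen} improves on these results already for constant $f$, the setting of Myers' theorem.
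\end{remark}

By a theorem of Guralnick and Lucchini, which rests on the classification of finite simple groups, it is enough to estimate the first Betti numbers of covers of $M$ modulo every prime. For this a weaker hypothesis suffices.

\begin{theorem}\label{t:betti}
Let $(M^n,g,f)$ be complete with $Rc_f\geq0$ and $Vol_f(M)<\infty$. Then $\dim H^1(M;\F_p)\leq Cn$ for every prime $p$.
\end{theorem}

\begin{corollary}\label{c:closed}
If $M^n$ is closed with $Rc_f\geq0$, or complete with nonnegative sectional curvature, then $\pi_1(M)$ can be generated by at most $Cn$ elements.
\end{corollary}

\begin{remark}
The proofs give $C=10^{13}$ in all three statements. We do not determine the best constant. In particular we do not know whether $\dim H^1(M;\F_p)\leq n$ always holds in Theorem \ref{t:betti}. For closed manifolds with $Rc\geq0$ this follows from \cite{KW} once $p$ exceeds an ineffective constant depending on $n$.
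\end{remark}

For the volume, a simpler argument gives the exact constant.

\begin{theorem}\label{t:vol}
Let $(M^n,g,f)$ be complete with $Rc_f\geq\lambda g$, $\lambda>0$, and suppose that the negative part of $f$ is integrable for $e^{-f}dv_g$. Then $f$ has a finite mean value $\bar f$ for this measure, and
\[
|\pi_1(M)|\,Vol_f(M)\leq\Big(\frac{2\pi e}{\lambda}\Big)^{n/2}e^{-\bar f}.
\]
\end{theorem}

\begin{remark}
Equality holds for $f=\lambda|x|^2/2$ on $\R^n$. The integrability assumption holds whenever $f$ is bounded below, as it is in the setting of \cite{N} and on every shrinking soliton. For solitons the inequality says that the Gaussian density of the universal cover is at most one, which goes back to \cite{CN,Y}.
\end{remark}

The proof of Theorem \ref{t:betti} uses a notion from additive combinatorics. We write $\Ent$ for Shannon entropy, with natural logarithms.

\begin{definition}
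Let $\Gamma$ be a finite vector space over $\F_p$. A \emph{conditioned variable} $\bX=(X\mid W)$ consists of a $\Gamma$-valued random variable $X$ and an auxiliary random variable $W$. Put $\Ent(\bX)=\Ent(X\mid W)$. The \emph{Ruzsa distance} between two conditioned variables is
\[
d(\bX,\bX')=\Ent(X-X'\mid W,W')-\tfrac12\Ent(\bX)-\tfrac12\Ent(\bX'),
\]
computed with independent copies of the pairs $(X,W)$ and $(X',W')$. Ordinary random variables are included by taking $W$ constant. We write $U_V$ for a variable uniformly distributed on a subspace $V$.
\end{definition}

\begin{theorem}\label{t:pfr}
There is an absolute constant $C_0$ such that for every conditioned variable $\bX$ on a finite vector space over $\F_p$, some subspace $V$ satisfies
\[
d(\bX,U_V)\leq C_0\log p\cdot d(\bX,\bX).
\]
\end{theorem}

\begin{remark}
This is a form of the polynomial Freiman-Ruzsa theorem of Gowers, Green, Manners and Tao, who proved it for $p=2$ in \cite{G1} and with $O(p^3)$ in place of $C_0\log p$ in \cite{G2}. Their result would give Theorem \ref{t:betti} with a constant depending on $p$. We need the logarithm, and we obtain it in Section 4 by modifying their argument.
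\end{remark}

Here is how these fit together. On a cover of $M$ with group $\F_p^r$, consider the entropy of the sheet reached by a Brownian path, given its endpoints in $M$. It grows from $0$ to $r\log p$ with time. At each scale, Theorem \ref{t:pfr} produces a subgroup which accounts for most of it. We will show that the remaining entropy can grow substantially only at scales where the normalized Fisher information of the heat kernel of $M$ drops, and that the total drop is at most $n/2$.

\section{Proofs of Theorems 1 and 2}

In this section $Rc_f\geq\lambda g$ with $\lambda\geq0$, and $m=e^{-f}dv_g$ is normalized to be a probability measure. Let $B_t$ be the diffusion generated by $\triangle_f=\triangle-\nabla f\cdot\nabla$. Let $P_t$ be its semigroup and $K_t(x,y)$ its symmetric kernel with respect to $m$. The diffusion is defined for all time and is reversible. We write $\E$ for expectation when $B_0$ has law $m$, and $\E_x$ when $B_0=x$.

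Let $Q_{a,b}:T_{B_a}M\to T_{B_b}M$ be the damped parallel transport, which solves $\frac{D}{db}Q_{a,b}=-Rc_f\circ Q_{a,b}$ with $Q_{a,a}=Id$. It depends only on $B|_{[a,b]}$ and has norm at most one. Reversing the path replaces it by its adjoint. We will use two standard facts, valid on any complete weighted manifold with $Rc_f\geq\lambda g$. For $u\in C_c^\infty$,
\begin{align}
|\nabla P_tu|^2&\leq\beta(t)\big(P_t(u^2)-(P_tu)^2\big),\label{e:rp}\\
\nabla P_tu(y)&=\E_y\big[Q_{0,t}^*\nabla u(B_t)\big].\label{e:der}
\end{align}
Here $\beta(t)=\lambda/(e^{2\lambda t}-1)\leq1/(2t)$, read as $1/(2t)$ if $\lambda=0$. See \cite[Section 4.7]{BGL} for (\ref{e:rp}), and \cite{EL} or \cite[Chapter 2]{Wa} for (\ref{e:der}). Both sides of (\ref{e:der}) are continuous from $W^{1,2}$ to $L^2$, so by completeness it holds almost everywhere for all $u\in W^{1,2}$.

Fix a connected normal cover $\hat M\to M$ with group $\Gamma=\F_p^r$. For a subspace $V\subset\Gamma$ let $M_V=\hat M/V$, with lifted measure $m_V$ and heat kernel $K^V_t$. Summing $K_t^V(x,\cdot)$ over the fibers gives the heat kernel of $M$. If $\hat B$ is a lift of $B$ to $M_V$, define
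\[
S^V_{a,b}=\nabla_y\log K^V_{b-a}(\hat B_a,y)\big|_{y=\hat B_b},
\]
regarded as a vector in $T_{B_b}M$. Since $M_V\to M$ is normal, this vector does not depend on the lift, and so it is a function of $B|_{[a,b]}$. When $V=\Gamma$ we have $M_V=M$ and we omit $V$ from the notation.

\begin{lemma}\label{l:score}
For $0\leq a<b\leq T$ and every $V$:

1) $\E[S^V_{a,b}\mid B_b]=0$ and $\E[\,|S^V_{a,b}|^2\mid B_b]\leq n\beta(b-a)$.

2) $\E[S^V_{a,b}\mid B_a,B_b]=S_{a,b}$.

3) $\E[Q_{b,T}S^V_{a,b}\mid\hat B_0,\hat B_T]=S^V_{0,T}$.
\end{lemma}

\begin{remark}
Part 1) is the only place in this section where the dimension enters. Its counterpart for the Ricci flow appears in \cite{Ba,CK}.
\end{remark}

\begin{proof}
Let $t=b-a$, let $v$ be a unit vector at $y\in M_V$, and let $\nu=K^V_t(\cdot,y)m_V$. On $M_V$, inequality (\ref{e:rp}) gives
\[
\Big(\int u(z)\,\partial_v\log K^V_t(z,y)\,d\nu(z)\Big)^2\leq\beta(t)\,Var_\nu(u).
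\]
By duality $\int|\partial_v\log K^V_t|^2d\nu\leq\beta(t)$, and the inequality extends to all $u\in L^2(\nu)$. Taking $u=1$ shows that $\partial_v\log K_t^V$ has mean zero. Summing over an orthonormal basis and using reversibility gives 1).

For 2), given $\hat B_a=z$ and $B_b$, the point $\hat B_b$ is distributed on its fiber with weights proportional to $K^V_t(z,\cdot)$. So the conditional mean of $S^V_{a,b}$ is $\sum\nabla K^V_t/\sum K^V_t=\nabla\log K_t$.

For 3), condition on $\hat B_a=z$ and put $u=K_t^V(z,\cdot)\in W^{1,2}$. Then $\hat B_b$ has law $u\,m_V$. For a compactly supported vector field $Y$ on $M_V$, reversing the path on $[b,T]$ and applying (\ref{e:der}) on $M_V$ gives
\[
\E\big[\langle Q_{b,T}\nabla\log u(\hat B_b),Y(\hat B_T)\rangle\mid\hat B_a=z\big]
=\int\langle\nabla P_{T-b}u,Y\rangle\,dm_V.
\]
Since $P_{T-b}u=K^V_{T-a}(z,\cdot)$, this says that $\E[Q_{b,T}S^V_{a,b}\mid\hat B_a,\hat B_T]=S^V_{a,T}$. If $a>0$, differentiate the identity $K^V_T(x,y)=\int K^V_a(x,z)K^V_{T-a}(z,y)\,dm_V(z)$ in $y$. This is allowed because $y\mapsto K^V_{T-a}(\cdot,y)$ is smooth with values in $L^2$. We get $\E[S^V_{a,T}\mid\hat B_0,\hat B_T]=S^V_{0,T}$, and 3) follows from the Markov property.
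\end{proof}

Choose a Borel section $\sigma:M\to\hat M$. Define $Z_{a,b}\in\Gamma$ by requiring that the lift of $B|_{[a,b]}$ which starts at $\sigma(B_a)$ end at $Z_{a,b}\cdot\sigma(B_b)$. Then $Z_{a,c}=Z_{a,b}+Z_{b,c}$, and reversing a path changes the sign of $Z$. For the diffusion started at $x$ put
\[
h_V(x,t)=\Ent(Z_{0,t}\bmod V\mid B_t),\qquad q_V(x,t)=\E_x|S^V_{0,t}-S_{0,t}|^2.
\]
The use of entropy to study Brownian motion on covers goes back to Kaimanovich \cite{K}.

\begin{lemma}\label{l:ent}
For every $x$ and $V$:

1) $h_V(x,t)=\int_0^tq_V(x,s)\,ds$, and $h_V(x,t)\to\log|\Gamma/V|$ as $t\to\infty$.

2) $\E_xh_V(B_a,t)\leq h_V(x,a+t)$ for $a\geq0$.
\end{lemma}

\begin{proof}
Let $u_t=K_t^V(\hat x,\cdot)$ for a lift $\hat x$ of $x$, and let $\phi_V(x,t)=\int u_t\log u_t\,dm_V$. This is finite because $u_t\in L^2$ and $m_V$ is finite. The definition of $h_V$ reads $h_V=\phi-\phi_V$. Differentiating $\int(u_t+\epsilon)\log(u_t+\epsilon)\,dm_V$ in $t$ and letting $\epsilon\to0$ gives
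\begin{equation}\label{e:db}
\phi_V(x,t)-\phi_V(x,t')=\int_t^{t'}\E_x|S^V_{0,s}|^2\,ds,\qquad0<t<t'.
\end{equation}
By part 2) of Lemma \ref{l:score}, $\E_x|S^V_{0,s}|^2=\E_x|S_{0,s}|^2+q_V(x,s)$. So $q_V$ is the time derivative of $h_V$.

As $t\to0$, the path stays in a simply connected ball about $x$ with probability tending to one, and on this event $Z_{0,t}$ is a function of $B_t$. Since $\Gamma$ is finite, $h_V(x,t)\to0$. As $t\to\infty$, the spectral theorem gives $u_t\to|\Gamma/V|^{-1}$ in $L^2$, so $\phi_V\to-\log|\Gamma/V|$ and $\phi\to0$. This proves 1).

Given $B_a$ and $B_{a+t}$, the variables $Z_{0,a}$ and $Z_{a,a+t}$ are independent. Conditioning does not increase entropy, and adding an independent variable does not decrease it. This proves 2).
\end{proof}

We come to the main estimate. It is essential that the error term is the same for all $V$, because $V$ will be chosen depending on the point and the scale.

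\begin{lemma}\label{l:main}
For each integer $j\geq1$ there is a function $\delta\geq0$ on $M\times(0,\infty)$ with
\[
\int_M\int_0^\infty\delta(x,T)\,dT\,dm(x)\leq20jn
\]
such that for almost every $x$, every subspace $V$ and every $t>0$,
\[
h_V(x,2^jt)\leq2h_V(x,t)+4\int_t^{2^jt}\delta(x,T)\,dT.
\]
\end{lemma}

\begin{proof}
We begin with a version of the Stam-Blachman projection argument for Fisher information \cite{St,Bl}. Take a partition $0=t_0<\dots<t_k=T$, put $\alpha_i=(t_i-t_{i-1})/T$, and define
\[
\mathcal{E}=\sum_{i=1}^k\alpha_iQ_{t_i,T}S_{t_{i-1},t_i}-S_{0,T}.
\]
This vector does not involve the cover.

By part 1) of Lemma \ref{l:score} and the Markov property, $S_{t_{i-1},t_i}$ has mean zero under $\E$ given $B|_{[t_i,T]}$. Both $Q_{t_i,T}$ and the later terms of the sum are functions of $B|_{[t_i,T]}$. So the terms of the sum are orthogonal. By part 3), $S_{0,T}$ is a conditional expectation of the sum. Writing $D(t)=t\,\E|S_{0,t}|^2$, we conclude that
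\[
\E|\mathcal{E}|^2\leq\frac1T\sum_i\alpha_i\big(D(\alpha_iT)-D(T)\big).
\]
Since $0\leq D\leq n/2$, the integral of $(D(\alpha_iT)-D(T))/T$ over any compact subinterval of $(0,\infty)$ is at most $\frac n2\log(1/\alpha_i)$. So if the proportions $\alpha_i$ are held fixed as $T$ varies, then
\begin{equation}\label{e:budget}
\int_0^\infty\E|\mathcal{E}|^2\,dT\leq\frac n2\sum_i\alpha_i\log\frac1{\alpha_i}\leq\frac n2\log k.
\end{equation}

Now let $\xi_i=S^V_{t_{i-1},t_i}-S_{t_{i-1},t_i}$. Part 3) of Lemma \ref{l:score} gives
\[
S^V_{0,T}-S_{0,T}=\E\Big[\sum_i\alpha_iQ_{t_i,T}\,\xi_i+\mathcal{E}\ \Big|\ \hat B_0,\hat B_T\Big].
\]
By part 2), $\xi_i$ has mean zero given $B_0$ and $B|_{[t_i,T]}$. So the terms $Q_{t_i,T}\xi_i$ are orthogonal even when the starting point is fixed. Put $\bar q(a,\ell)=\E_xq_V(B_a,\ell)$. For almost every $x$ we obtain
\begin{equation}\label{e:stam}
q_V(x,T)\leq2\sum_i\alpha_i^2\,\bar q(t_{i-1},t_i-t_{i-1})+2\,\E_x|\mathcal{E}|^2.
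\end{equation}

Next we average over partitions. Let $L=20j$. For $\alpha\in[e^{-L},1]$ put $\ell=\alpha T$ and cut $[0,T]$ at those of the points $T-\ell,T-2\ell,\dots$ which are positive. This gives intervals of length $\ell$, and possibly a first interval of length $\ell_0<\ell$. Let $\mathcal{E}_{T,\alpha}$ be the corresponding vector and set
\[
\delta(x,T)=\frac1L\int_{e^{-L}}^1\E_x|\mathcal{E}_{T,\alpha}|^2\,\frac{d\alpha}{\alpha}.
\]
The proportions of the partition depend only on $\alpha$, and it has at most $e^{2L}$ intervals. So (\ref{e:budget}) gives $\iint\delta\leq nL$, as required.

By Fubini's theorem, for almost every $x$ the inequality (\ref{e:stam}) holds for all $V$ and almost all $(T,\alpha)$. Fix such an $x$. Integrate (\ref{e:stam}) against $d\alpha/(L\alpha)=d\ell/(L\ell)$ and over $T\in[s,2s]$. We estimate the resulting integral of $\sum_i\alpha_i^2\bar q$ in two parts.

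An interval of full length is $[a,a+\ell]$, where $T=a+i\ell$ for some $i\geq1$. In the variables $(a,\ell)$, the function $\bar q(a,\ell)$ is integrated over $a+\ell\leq2s$ with weight at most
\[
\frac1L\sum_{i\geq1,\ a+i\ell\geq s}\frac{\ell}{(a+i\ell)^2}\leq\frac1L\Big(\frac{\ell}{T_0^2}+\frac1{T_0}\Big)\leq\frac2{Ls}.
\]
Here $T_0\geq\max(s,\ell)$ is the first value of $a+i\ell$ in the sum. By Lemma \ref{l:ent},
\[
\int_0^{2s-a}\bar q(a,\ell)\,d\ell=\E_xh_V(B_a,2s-a)\leq h_V(x,2s).
\]
Integrating over $0\leq a\leq2s$, these intervals contribute at most $\frac4Lh_V(x,2s)$.

For the short first interval we have $T=\ell_0+i\ell$ with $i\geq1$. So $q_V(x,\ell_0)$ is integrated over $\ell_0\leq2s$ with weight at most
\[
\frac1L\int_{\ell_0}^\infty\sum_{i\geq1}\frac{\ell_0^2}{i^2\ell^2}\,\frac{d\ell}{\ell}=\frac{\pi^2}{12L}\leq\frac1L.
\]
This contributes at most $\frac1Lh_V(x,2s)$. Altogether,
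\[
h_V(x,2s)-h_V(x,s)\leq\frac{10}Lh_V(x,2s)+2\int_s^{2s}\delta(x,T)\,dT.
\]
Apply this for $s=t,2t,\dots,2^{j-1}t$. Since $(1-10/L)^j=(1-\frac1{2j})^j\geq\frac12$, the lemma follows.
\end{proof}

We now combine this with Theorem \ref{t:pfr}, whose proof uses no geometry.

\begin{proof}[Proof of Theorem \ref{t:betti}]
Any $r$ linearly independent classes in $H^1(M;\F_p)$ define a surjection $\pi_1(M)\to\Gamma=\F_p^r$, and hence a cover as above. Let $h_0$ be $h_V$ for $V=0$, and put $h(t)=\int h_0(x,t)\,dm(x)$. By Lemma \ref{l:ent}, $h$ increases from $0$ to $\log|\Gamma|$.

Let $\bZ_{x,t}$ be the conditioned variable $(Z_{0,t}\mid B_t)$ for the diffusion started at $x$. Choose $x$ with law $m$ and run two independent paths from $x$ for time $t$. Reversing one and following it by the other produces a stationary path of duration $2t$. Therefore
\begin{equation}\label{e:doub}
\int d(\bZ_{x,t},\bZ_{x,t})\,dm(x)=\Ent(Z_{0,2t}\mid B_0,B_t,B_{2t})-h(t)\leq h(2t)-h(t).
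\end{equation}

For any subspace $V$ we have $\Ent(Z_{0,t}-U_V\mid B_t)=\log|V|+h_V(x,t)$, and so
\[
2d(\bZ_{x,t},U_V)=\log|V|+2h_V(x,t)-h_0(x,t).
\]
Also $h_0\leq\log|V|+h_V$ at all times. With Lemma \ref{l:main} this gives, for almost every $x$ and all $V$,
\[
h_0(x,2^jt)-h_0(x,t)\leq2d(\bZ_{x,t},U_V)+4\int_t^{2^jt}\delta(x,T)\,dT.
\]
Put $\Lambda=C_0\log p$. By Theorem \ref{t:pfr} we may replace the first term on the right by $2\Lambda\,d(\bZ_{x,t},\bZ_{x,t})$. Integrating in $x$ and using (\ref{e:doub}),
\[
h(2^jt)-h(t)\leq2\Lambda\big(h(2t)-h(t)\big)+4\int_M\int_t^{2^jt}\delta\,dT\,dm.
\]
Sum over $t=2^k$, $k\in\mathbb{Z}$. The sums telescope, and we find
\[
j\log|\Gamma|\leq2\Lambda\log|\Gamma|+80j^2n.
\]
Take $j=\lceil4\Lambda\rceil\leq5\Lambda$. Then $r\log p\leq160jn$, and so $r\leq C_1n$ with $C_1=800C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gen} and Corollary \ref{c:closed}]
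The theorem of Guralnick \cite{Gu} and Lucchini \cite{Lu} states that if every Sylow subgroup of a finite group $G$ can be generated by $k$ elements, then $G$ can be generated by $k+1$ elements.

Let $M$ be as in Theorem \ref{t:betti}, and let $G$ be a subgroup of a finite quotient of $\pi_1(M)$. Let $P$ be a Sylow $p$-subgroup of $G$. Its preimage in $\pi_1(M)$ is the fundamental group of a finite cover $M'$, to which Theorem \ref{t:betti} applies. By Burnside's basis theorem, the least number of generators of $P$ is
\[
\dim Hom(P,\F_p)\leq\dim H^1(M';\F_p)\leq C_1n.
\]
So $G$ is generated by at most $C_1n+1$ elements.

If $Rc_f\geq\lambda g$ with $\lambda>0$, then $Vol_f(M)$ and $\pi_1(M)$ are finite by \cite{Mo,WW}. This proves Theorem \ref{t:gen}.

If $M$ is closed with $Rc_f\geq0$, the splitting theorem implies that $\pi_1(M)$ has a normal subgroup $\mathbb{Z}^k$ of finite index with $k\leq n$; see \cite{WW}. So $C_1n+1+n$ generators suffice. A complete manifold of nonnegative sectional curvature is homotopy equivalent to its soul, which is closed and nonnegatively curved. Thus $C=C_1+2$ works in all cases.
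\end{proof}

\section{Proof of Theorem 3}

Here we integrate the first part of Lemma \ref{l:score} over all times and compare the result with the short time behavior of the heat kernel. A cutoff is needed because nothing is assumed at infinity.

\begin{proof}[Proof of Theorem \ref{t:vol}]
Pass to the universal cover, which is a finite cover, and add a constant to $f$ so that $m$ is a probability measure. We must show that $\int f\,dm\leq\frac n2\log(2\pi e/\lambda)$. Let $0\leq\chi\leq1$ be Lipschitz with compact support. Since $\phi(x,t)=\int K_t\log K_t\,dm$ tends to zero as $t\to\infty$, (\ref{e:db}) gives
\[
\int\chi\,\phi(\cdot,t)\,dm=\int_t^\infty\E\big[\chi(B_0)|S_{0,s}|^2\big]\,ds.
\]

By Lemma \ref{l:score} the integrand is at most $n\beta(s)$, and we use this for $s\geq1$. For $s\leq1$ we replace $\chi(B_0)$ by $\chi(B_s)$. Bismut's formula \cite{EL,Wa} states that
\[
\partial_vP_su(y)=\frac1{\sqrt2\,s}\,\E_y\Big[u(B_s)\int_0^s\langle Q_{0,\tau}v,db_\tau\rangle\Big],
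\]
where $b$ is the standard Brownian motion driving $B$. As $\|Q\|\leq1$, the Burkholder inequality and duality give $\E|S_{0,s}|^4\leq c(n)s^{-2}$. Also $\E|\chi(B_0)-\chi(B_s)|^2\leq2s\|\nabla\chi\|_2^2$, by the spectral theorem. So Lemma \ref{l:score} and the Cauchy-Schwarz inequality give
\[
\E\big[\chi(B_0)|S_{0,s}|^2\big]\leq n\beta(s)\int\chi\,dm+c'(n)s^{-1/2}\|\nabla\chi\|_2.
\]
Hence for $t\leq1$,
\begin{equation}\label{e:up}
\int\chi\,\phi(\cdot,t)\,dm\leq-\frac n2\log(1-e^{-2\lambda t})\int\chi\,dm+\epsilon(\chi),
\end{equation}
where $\epsilon(\chi)=c(n,\lambda)\big(\|\nabla\chi\|_2+\|1-\chi\|_1\big)$.

For a lower bound, let $x$ lie in the support of $\chi$ and put $\eta_x=\psi(dist(x,\cdot)^2)$. Here $\psi$ is smooth and nondecreasing, equals the identity near $0$, and becomes constant before the square of the least injectivity radius on that support. As $t\to0$ we have, uniformly in $x$,
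\[
P_t\eta_x(x)=2nt+o(t),\qquad\int e^{-\eta_x/4t}dm=(4\pi t)^{n/2}e^{-f(x)}(1+o(1)).
\]
By Jensen's inequality,
\[
\phi(x,t)\geq-\frac{P_t\eta_x(x)}{4t}-\log\int e^{-\eta_x/4t}dm=f(x)-\frac n2\log(4\pi et)+o(1).
\]
Inserting this in (\ref{e:up}) and letting $t\to0$ gives
\[
\int\chi f\,dm\leq\frac n2\log\frac{2\pi e}{\lambda}\int\chi\,dm+\epsilon(\chi).
\]
By completeness we can let $\chi$ increase to $1$ with $\sup|\nabla\chi|\to0$, so that $\epsilon(\chi)\to0$. Monotone convergence, applied to the positive and negative parts of $f$, finishes the proof.
\end{proof}

\section{Proof of Theorem 4}

We identify two conditioned variables if the conditional law of $X$ given $W$, viewed as a random probability measure on $\Gamma$, has the same distribution for both. All quantities below depend only on this distribution. The distance $d$ is an average of distances between conditional laws. It is therefore nonnegative and symmetric and satisfies the triangle inequality; see \cite{T,G1}. We also use two standard inequalities from the same sources, along with their conditional forms. If $X,Y,Z$ are independent, then
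\begin{equation}\label{e:kv}
\Ent(X+Y+Z)+\Ent(X)\leq\Ent(X+Y)+\Ent(X+Z).
\end{equation}
If $Z$ is a function of $X$ and also a function of $Y$, then
\begin{equation}\label{e:sub}
\Ent(Z)+\Ent(X,Y)\leq\Ent(X)+\Ent(Y).
\end{equation}

Write $k(\bX)=d(\bX,\bX)$ and $a\bX=(aX\mid W)$. Call $\bX$ \emph{balanced} if $a\bX=\bX$ for all $a\in\F_p^*$. For any $\bX$, the variable $\bX^\circ=(aX\mid W,a)$ is balanced, where $a$ is independent of $(X,W)$ and uniform on $\F_p^*$. In this section $(X_i,W_i)$ denote independent copies of $(X,W)$, and \emph{all entropies involving the $X_i$ are conditioned on all of the $W_i$}.

The factor $\log p$ comes only from the following estimate for dilates, a version of which is in \cite{G2}.

\begin{lemma}\label{l:dil}
$k(\bX^\circ)\leq9\log p\cdot k(\bX)$.
\end{lemma}

\begin{proof}
Let $h=\Ent(\bX)$ and $\kappa(a)=d(\bX,a\bX)=\Ent(X_1-aX_2)-h$ for $a\in\F_p^*$. The triangle inequality gives $\kappa(ab)\leq\kappa(a)+\kappa(b)$. For $1\leq a\leq p-2$, the variable $X_1-(a+1)X_2$ is a function of $(X_1,X_2)$ and also of $(X_1-X_2-X_3,\ X_3-aX_2)$. Together these pairs determine $(X_1,X_2,X_3)$. By (\ref{e:kv}), $\Ent(X_1-X_2-X_3)\leq h+2\kappa(1)$. So (\ref{e:sub}) gives
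\[
\kappa(a+1)\leq\kappa(a)+2\kappa(1).
\]
Binary expansion now shows that $\kappa(a)\leq(1+5\log_2a)\kappa(1)$ for $1\leq a<p$. Finally, $k(\bX^\circ)$ is the average of the $\kappa(a)$.
\end{proof}

As in \cite{G1}, we now look for a nearby variable with smaller $k$. The first half of the next proof uses the fibring inequality of \cite{G1}, written in terms of Ar{\i}kan's polar transform \cite{Ar}. The second half applies a random invertible matrix. It then uses the familiar pigeonhole argument for reducing mutual information by conditioning (see for instance \cite{RT}), and a variant of the entropic Balog-Szemer\'edi-Gowers lemma \cite{T,G1}.

\begin{lemma}\label{l:dec}
Let $N=256$. If $\bX$ is balanced, then there is a balanced $\bY$ with
\[
k(\bY)\leq(1-1/N)\,k(\bX),\qquad d(\bX,\bY)\leq6N^2k(\bX).
\]
\end{lemma}

\begin{proof}
Let $h=\Ent(\bX)$ and $k=k(\bX)$. Since $\bX$ is balanced, $\Ent(aX_1+bX_2)=h+k$ for all nonzero $a,b$. By (\ref{e:kv}), every linear form in $X_0,\dots,X_N$ has entropy at most $h+Nk$. So any $q$ linearly independent forms have joint entropy at most $q(h+Nk)$. Their joint entropy is also at least $qh$. To see this, choose $q$ of the variables on which the forms have an invertible matrix, and condition on the others.

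Suppose $\ell_0,\dots,\ell_q$ are linearly independent forms in $X_1,\dots,X_N$, and let
\begin{equation}\label{e:form}
\bY=(\ell_0\mid\ell_1,\dots,\ell_q,W_1,\dots,W_N).
\end{equation}
Multiplying all the $X_i$ by the same scalar shows that $\bY$ is balanced. The bounds just proved give $\Ent(\bY)\geq h-N^2k$ and $\Ent(\ell_0-X_0\mid\ell_1,\dots,\ell_q)\leq h+N^2k$. Hence
\begin{equation}\label{e:near}
d(\bX,\bY)\leq2N^2k.
\end{equation}

Define $\bX^+=(X_1+X_2\mid W_1,W_2)$ and $\bX^-=(X_1\mid X_1-X_2,W_1,W_2)$, so that $\Ent(\bX^\pm)=h\pm k$. The inequality
\[
\Ent(X_1+X_2\mid X_1+X_2-X_3-X_4)\geq\Ent(X_1+X_2\mid X_1-X_3,\ X_2-X_4)
\]
says that $\Ent((\bX^+)^-)\geq\Ent((\bX^-)^+)$. Equivalently,
\[
k(\bX^+)+k(\bX^-)\leq2k.
\]
So the $2^i$ variables obtained by applying these operations $i\leq7$ times have values of $k(\cdot)$ summing to at most $2^ik$. Each is of the form (\ref{e:form}). If one of these values is at most $(1-1/N)k$, we are done by (\ref{e:near}). Otherwise each is at most $2^ik-(2^i-1)(1-1/N)k\leq2k$. Applying the same operation eight times in succession then gives
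\begin{equation}\label{e:range}
\begin{aligned}
\Ent(X_1+\dots+X_N)&\leq h+16k,\\
\Ent(X_1\mid X_1-X_2,\dots,X_1-X_N)&\geq h-16k.
\end{aligned}
\end{equation}

In this case let $A$ be uniform on $GL_N(\F_p)$ and independent of everything else. Put $F_i=\sum_{l=1}^NA_{il}X_l$ and
\[
\eta_i=\Ent(F_{i+1}\mid F_1,\dots,F_i,A),\qquad0\leq i\leq N-1.
\]
Since $\bX$ is balanced, every linear form in $X_1,\dots,X_N$ has the entropy of a sum of at most $N$ of the variables. So $\eta_0\leq h+16k$.

Next, $\eta_{N-1}$ is the entropy of $(X_1,\dots,X_N)$ given $A$ and all forms which vanish on a certain nonzero vector $v$ determined by $A$. After rescaling and permuting the variables we may assume that $v=(1,\dots,1,0,\dots,0)$, with $q\geq1$ ones. For this $A$ the entropy in question is $\Ent(X_1\mid X_1-X_2,\dots,X_1-X_q)$. So (\ref{e:range}) gives $\eta_{N-1}\geq h-16k$. It follows that for some $i\leq N-2$,
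\[
\eta_i-\eta_{i+1}\leq\frac{32k}{N-1}\leq\frac k6.
\]

Let $\Omega=(A,F_1,\dots,F_i,W_1,\dots,W_N)$, $G=F_{i+1}$ and $F=F_{i+2}$. Let $F'$ be a conditionally independent copy of $F$ given $(G,\Omega)$. Then
\[
\Ent(F,F',G\mid\Omega)=\eta_i+2\eta_{i+1}.
\]
The law of $A$ is invariant under row operations. So every nonzero linear combination of $F$ and $G$ has entropy $\eta_i$ given $\Omega$, and likewise for $F'$ and $G$. For $a\in\F_p^*$, the variable
\[
F-aF'=(F+aG)-a(F'+G)
\]
is a function of $(F,F')$ and also of $(F+aG,F'+G)$. Each of these pairs has entropy at most $2\eta_i$ given $\Omega$, and together they determine $(F,F',G)$. By (\ref{e:sub}),
\[
\Ent(F-aF'\mid G,\Omega)\leq\Ent(F-aF'\mid\Omega)\leq3\eta_i-2\eta_{i+1}.
\]

For each value of $(G,\Omega)$ let $Y$ be an ordinary random variable with the corresponding conditional law of $F$. The mean of $\Ent(Y)$ is $\eta_{i+1}$. So the mean of $d(Y,aY)$ is at most $3(\eta_i-\eta_{i+1})\leq k/2$. Averaging over $a$, the mean of $k(Y^\circ)$ is at most $k/2$. Since $\bX$ is balanced, $d(\bX,Y^\circ)=d(\bX,Y)$, and by (\ref{e:near}) this has mean at most $2N^2k$. Hence for some value of $(G,\Omega)$,
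\[
k(Y^\circ)+\frac{d(\bX,Y^\circ)}{8N^2}\leq\frac34k.
\]
We take $\bY=Y^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pfr}]
Let $\bX_0=\bX^\circ$ and $k_0=k(\bX_0)$. Iterating Lemma \ref{l:dec} and using the triangle inequality, we obtain $\bX_1,\bX_2,\dots$ with $k(\bX_i)\to0$ and $d(\bX_0,\bX_i)\leq6N^3k_0$. By Markov's inequality, some conditional law $Y_i$ of $\bX_i$ satisfies both
\[
d(\bX_0,Y_i)\leq18N^3k_0,\qquad d(\bX_i,Y_i)\leq3k(\bX_i).
\]
The second inequality gives $d(Y_i,Y_i)\leq6k(\bX_i)\to0$. As $\Gamma$ is finite, a subsequence converges in law to some $Y$ with $d(Y,Y)=0$ and $d(\bX_0,Y)\leq18N^3k_0$.

Let $Y'$ be an independent copy of $Y$. The equation $d(Y,Y)=0$ says that $Y-Y'$ is independent of $Y'$. So the law of $Y$ is invariant under translation by differences of points in its support. Thus $Y$ is uniform on a coset of a subgroup $V$, which is a subspace. The distance is invariant under translations, and $U_V$ is invariant under dilations. Using Lemma \ref{l:dil},
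\[
d(\bX,U_V)=d(\bX_0,Y)\leq162N^3\log p\cdot d(\bX,\bX).
\]
This proves the theorem with $C_0=162\cdot256^3$, for which $800C_0+2<10^{13}$.
\end{proof}

\end{document}
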